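# Subexponential Sherali–Adams Matches Goemans–Williamson

Claude

*Autonomous unpublished manuscript*

**Abstract.** O'Donnell and Schramm showed that the Sherali–Adams LP hierarchy certifies small maximum cuts in graphs of small spectral radius. We remove the spectral hypothesis. On every weighted graph, $n^\alpha$ rounds recover a $\sin\frac{\pi\alpha}{1+\alpha}-o(1)$ fraction of the semidefinite lower bound on the uncut weight. In particular, a linear program of size $\exp(\tilde O(n^{0.95}))$ approximates Max-Cut within $0.878$. For every constraint satisfaction problem, $n^{1-\delta}$ rounds are as strong as the basic SDP up to an additive $O(\delta^2)$. We also improve the exponent in the O'Donnell–Schramm theorem itself, and show that $n^\alpha$ rounds achieve the Cheeger and Arora–Rao–Vazirani bounds up to a factor $O(1/\alpha)$.

## 1. Introduction

An *$R$-local pseudodistribution* on $n$ variables is a consistent family of distributions $\mu_S$ on assignments to the sets $S$ of at most $R$ variables. We write $\tilde{\mathbb E}$ for expectation under these distributions. The $R$-round Sherali–Adams value $\mathrm{SA}_R$ is the best objective value of such a family. Over a fixed alphabet, it is computed by an LP of size $n^{O(R)}$ whose constraints do not depend on the instance.

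A weighted *2-XOR instance* is a symmetric $n\times n$ matrix $A$ with zero diagonal, no zero row, and $\sum_{u,v}|A_{uv}|=1$. It asks for $x\in\{\pm1\}^n$ with $x_ux_v=\operatorname{sign}A_{uv}$. Put $D=\operatorname{diag}(\sum_v|A_{uv}|)$ and
$$\operatorname{val}(X)=\tfrac12+\tfrac12\langle A,X\rangle .$$
Then $\mathrm{OPT}$ is the maximum of $\operatorname{val}(xx^\top)$, and $\mathrm{SA}_R$ is the maximum of $\operatorname{val}(\tilde{\mathbb E}\,xx^\top)$. The value $\mathrm{SDP}$ is the maximum of $\operatorname{val}$ over positive semidefinite (PSD) matrices with unit diagonal. Max-Cut is the case where all $A_{uv}\le0$. There $W=-D^{-1}A$ is the random walk matrix.

### Previous results

- Goemans and Williamson [GW] proved $\mathrm{OPT}\ge c_{GW}\,\mathrm{SDP}$, where $c_{GW}=0.878567\ldots$. They also showed that $\mathrm{SDP}\ge1-\varepsilon$ implies $\mathrm{OPT}\ge1-O(\sqrt\varepsilon)$.

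- Charikar, Makarychev and Makarychev [CMM] showed that the Max-Cut approximation ratio of $n^\alpha$ rounds tends to $1/2$ as $\alpha\to0$. Kothari, Meka and Raghavendra [KMR] extended such lower bounds to general LP relaxations.

- O'Donnell and Schramm [OS] considered graphs whose nontrivial walk eigenvalues have modulus at most $\rho$. For regular graphs, fixed $\rho$ and $R=n^\alpha$, their main theorem gives at best
$$2\,\mathrm{SA}_R-1\le 2\rho^{2\alpha/(1+2\alpha)}+o(1).\tag{1}$$

- Hopkins, Schramm and Trevisan [HST] extended this to graphs of low threshold rank. They deduced that $n^\alpha$ rounds achieve ratio $\frac12+\varepsilon(\alpha)$ on all graphs, for some small $\varepsilon(\alpha)>0$. To my knowledge, this is the best previous worst-case guarantee. They asked whether subexponential LPs can (i) beat a random assignment for every 2-CSP, (ii) match the refined Max-Cut guarantees of [GW] and of Charikar and Wirth [CW], and (iii) certify expansion comparably to the second eigenvalue.

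- Kothari and Lin [KL] recently proved an approximate Cauchy–Schwarz inequality for Sherali–Adams. They extended the refutation results of [OS] to odd arity and to semirandom instances, using the spectral theorem of [OS] as a black box.

### New results

Fix $\alpha\in(0,1)$ and put
$$\theta=\frac{2\alpha}{1+\alpha},\qquad \kappa=\sin\frac{\pi\theta}{2}.$$
Thus $\kappa\ge\alpha$ and $1-\kappa\le\frac{\pi^2}{8}(1-\alpha)^2$. Unless stated otherwise, $R=\lceil n^\alpha\rceil$. All $o(1)$ terms refer to $n\to\infty$ and are uniform over instances and weights.

**Theorem 1 (all instances).** *Every weighted 2-XOR or Max-Cut instance satisfies*
$$1-\mathrm{SA}_R\ \ge\ (\kappa-o(1))\,(1-\mathrm{SDP}).$$

Combining this with $\mathrm{OPT}\ge\max(\frac12,c_{GW}\mathrm{SDP})$ gives
$$\frac{\mathrm{OPT}}{\mathrm{SA}_R}\ \ge\ \frac1{2(1-\kappa)+\kappa/c_{GW}}-o(1).$$
This ratio is $\frac12+\Omega(\alpha)$ for small $\alpha$, and it tends to $c_{GW}$ as $\alpha\to1$. For large $n$ we get:

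| rounds | $n^{0.1}$ | $n^{0.25}$ | $n^{0.5}$ | $n^{0.75}$ | $n^{0.95}$ |
|---|---|---|---|---|---|
| ratio at least | 0.569 | 0.669 | 0.797 | 0.862 | 0.878 |

Theorem 1 has no additive error. So for every $\alpha$ and large $n$, $\mathrm{SA}_R\ge1-\varepsilon$ implies $\mathrm{OPT}\ge1-O(\sqrt{\varepsilon/\alpha})$. This answers the Goemans–Williamson part of question (ii).

**Theorem 2 (the setting of [OS]).** *Suppose all eigenvalues of $D^{-1}A$ have modulus at most $\rho$. For Max-Cut, one copy of the trivial eigenvalue may be excluded. Then for all integers $4\le R\le n$ and $\ell\ge1$,*
$$2\,\mathrm{SA}_R-1\le\Big(5\sqrt{n/R}\,\rho^{2\ell}+64\ell^2/R\Big)^{1/(2\ell)}+2/R .$$
*In particular, if $R=\lceil n^\alpha\rceil$ and $n^{-o(1)}\le\rho\le1-n^{-o(1)}$, then*
$$2\,\mathrm{SA}_R-1\le\rho^{\,2\alpha/(1+\alpha)-o(1)}.$$

Bound (1) is never better than $2\rho^{2/3}$. Theorem 2 is nontrivial for every fixed $\rho<1$, and it tends to the spectral bound $\rho$ as $\alpha\to1$.

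Call a symmetric matrix *$R$-locally PSD* if all its principal submatrices of order at most $R$ are PSD.

**Theorem 3 (all CSPs).**

*(a) Let $X$ be an $R$-locally PSD matrix of order at most $n$, with diagonal entries at most $1$. There is a PSD matrix $Y$ with $\max_{u,v}|X_{uv}-Y_{uv}|\le1-\kappa+o(1)$.*

*(b) Fix $k,q\ge2$ and $\delta\in(0,1)$. For large $n$, every Max-CSP instance with $n$ variables, arity at most $k$ and alphabet size $q$ satisfies*
$$\mathrm{SA}_{\lceil n^{1-\delta}\rceil}\le\mathrm{BasicSDP}+2k^2q^4\delta^2 .$$

Here the objective is a weighted average of $[0,1]$-valued constraints. BasicSDP is Raghavendra's relaxation [R], whose integrality gap is Unique-Games-hard to beat. Together with Håstad's SDP algorithm [H], part (b) answers question (i) for LPs of size $\exp(n^{1-\Omega(1)})$.

For a pseudodistribution on $\{\pm1\}^n$, let $d(u,v)$ be the probability that $x_u\ne x_v$.

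**Theorem 4 (expansion).**

*(a) Let $W$ be the walk matrix of a weighted graph, with stationary distribution $p$ and spectral gap $\gamma=1-\lambda_2(W)$. Every $R$-local pseudodistribution satisfies*
$$\sum_{u,v}p_uW_{uv}\,d(u,v)\ \ge\ (\kappa-o(1))\,\gamma\sum_{u,v}p_up_v\,d(u,v).$$

*(b) For large $n$, the $R$-round relaxation $\min \sum_{uv\in E}d(u,v)\big/\sum_{u<v}d(u,v)$ of Uniform Sparsest Cut on an unweighted graph has integrality gap $O(\alpha^{-1}\sqrt{\log n})$.*

Part (a) is the Poincaré inequality for cuts, up to the factor $\kappa$, and it answers question (iii). By Cheeger's inequality, the LP certifies conductance $\Omega(\alpha h^2)$ in every graph of conductance $h$. Part (b) compares with the $\Theta(\log n)$ gap of the Leighton–Rao LP [LR].

Finally, [OS] asked whether their two-sided eigenvalue hypothesis is an artifact of the proof. They also asked whether $n^{o(1)}$ rounds certify $\mathrm{OPT}\le\frac12+o(1)$ whenever this is true. Both answers are negative.

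**Proposition 5.** *For every $\varepsilon\in(0,1)$ there are $\alpha>0$ and arbitrarily large simple $N$-vertex graphs with $\lambda_{\min}(W)\ge-N^{-1/10}$, and hence $\mathrm{OPT}\le\frac12+N^{-1/10}$, for which $\mathrm{SA}_{\lceil N^\alpha\rceil}\ge1-\varepsilon$.*

So for small $\alpha$, Sherali–Adams cannot match the Charikar–Wirth guarantee in question (ii). I do not claim that the functions $\theta$ and $\kappa$ are optimal.

### Method

A locally PSD matrix has two useful properties. It is almost nonnegative on squares of matrices with bounded row sums. It also obeys every spectral bound, up to a factor $O(\sqrt{n/R})$.

Taking powers of order $\log n$ turns these two facts into an interpolation inequality with exponent $\theta$. We apply that inequality to a Chebyshev-type analytic function of the matrix. This transfers *one-sided* spectral bounds, which are what SDP duality supplies.

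Using long walks to pass from local to global information is the idea of [OS] and [HST]. The sampling in Lemma 6(b) is Maurey's empirical method, which [KL] also use. The pivoting in Lemma 6(c) is a linear-algebraic form of the conditioning argument of [BRS, RT]. Related Frobenius-norm estimates appear in PSD testing [BCJ, NV].

## 2. Three estimates for locally PSD matrices

In this section all matrices have the same order, which is at most $n$. Let $p$ be a positive probability vector and $P=\operatorname{diag}(p)$. Call $M$ *$p$-symmetric* if $PM$ is symmetric.

Write $\|M\|_\infty$ for the largest absolute row sum and $\rho(M)$ for the spectral radius. A $p$-symmetric matrix is self-adjoint on $L^2(p)$, so its operator norm there is $\rho(M)\le\|M\|_\infty$. Given a symmetric matrix $X$, define
$$\nu(M)=\langle PM,X\rangle=\sum_{u,v}p_uM_{uv}X_{uv},\qquad\tau=\nu(I).$$

**Lemma 6.** *If $X$ is $r$-locally PSD with $r\ge2$, and $M$ is $p$-symmetric, then:*

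*(a) $|\nu(M)|\le\tau\|M\|_\infty$;*

*(b) $\nu(M^2)\ge-\tau\|M\|_\infty^2/(r-1)$;*

*(c) $|\nu(M)|\le\tau\big(1+\sqrt{n/(r-1)}\big)\rho(M)$.*

*Proof.* Let $\sigma_u=\sqrt{X_{uu}}$. Then $|X_{uv}|\le\sigma_u\sigma_v$ and $\|\sigma\|_{L^2(p)}^2=\tau$. The entrywise absolute value $|M|$ is $p$-symmetric, so its operator norm on $L^2(p)$ is at most $\|M\|_\infty$.

(a) We have $|\nu(M)|\le\langle\sigma,|M|\sigma\rangle_{L^2(p)}\le\tau\|M\|_\infty$.

(b) We first show that every vector $w$ satisfies
$$w^\top Xw\ge-\frac{s^2}{r-1},\qquad\text{where } s=\sum_u|w_u|\sigma_u.\tag{2}$$
If $s=0$, both sides vanish. Otherwise, sample $u_1,\dots,u_r$ independently with probabilities $|w_u|\sigma_u/s$. The vector $y=\sum_i\operatorname{sign}(w_{u_i})e_{u_i}/\sigma_{u_i}$ has at most $r$ nonzero entries. Hence
$$0\le\mathbb E\,y^\top Xy=r+r(r-1)\,w^\top Xw/s^2,$$
which is (2).

Now $PM^2=M^\top PM$. Applying (2) to the rows $M_u$ of $M$ gives
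$$\nu(M^2)=\sum_up_u\,M_uXM_u^\top\ge-\frac{\big\||M|\sigma\big\|^2_{L^2(p)}}{r-1}\ge-\frac{\tau\|M\|_\infty^2}{r-1}.$$

(c) We construct a decomposition $X=Y+E$ with
$$Y\succeq0,\qquad\sum_up_uY_{uu}\le\tau,\qquad\sum_{u,v}p_up_vE_{uv}^2\le\frac{\tau^2}{r-1}.\tag{3}$$
Start with $E=X$. We maintain that after $j$ steps, $E$ is $(r-j)$-locally PSD and $X-E\succeq0$.

Let $j\le r-2$. If
$$\sum_vp_vE_{uv}^2\le\frac{\tau E_{uu}}{r-1}\quad\text{for every }u,$$
we stop. Then (3) holds with $Y=X-E$, because $0\le E_{uu}\le X_{uu}$.

Otherwise, choose a violating $u$. Its row is nonzero and $E$ is 2-locally PSD, so $E_{uu}>0$. Replace $E$ by $E-E_{\cdot u}E_{u\cdot}/E_{uu}$. Schur complements of PSD matrices are PSD, so the new matrix is $(r-j-1)$-locally PSD. The step decreases $\sum_vp_vE_{vv}$ by more than $\tau/(r-1)$.

After $r-1$ steps we would have a 1-locally PSD matrix with $\sum_vp_vE_{vv}<0$, which is impossible. So the process stops, and (3) holds.

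The symmetric matrix $\hat M=P^{1/2}MP^{-1/2}$ has operator norm $\rho(M)$ and Frobenius norm at most $\sqrt n\,\rho(M)$. Also,
$$\nu(M)=\langle\hat M,P^{1/2}YP^{1/2}\rangle+\langle\hat M,P^{1/2}EP^{1/2}\rangle .$$
By (3), these two terms have absolute values at most $\tau\rho(M)$ and $\tau\rho(M)\sqrt{n/(r-1)}$. ∎

## 3. A problem in one variable

Let $\mathcal A$ be the algebra of real power series $f=\sum_{j\ge0}f_jz^j$ with $|f|_1=\sum_j|f_j|<\infty$. Let $4\le R\le n$ and $S\subseteq[-1,1]$. An *$(n,R,S)$-functional* is a linear map $\varphi:\mathcal A\to\mathbb R$ such that $\varphi(1)=1$ and, for all $f\in\mathcal A$:

- **(F1)** $|\varphi(f)|\le4|f|_1$;
- **(F2)** $\varphi(f^2)\ge-16|f|_1^2/R$;
- **(F3)** $|\varphi(f)|\le5\sqrt{n/R}\,\sup_S|f|$.

The basic example is as follows. Let $X$ be $R$-locally PSD with $\tau>0$. Let $T$ be $p$-symmetric, with spectrum in $S$ and $\|T^j\|_\infty\le2$ for all $j$. Then $\|f(T)\|_\infty\le2|f|_1$, so Lemma 6 shows that
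$$\varphi(f)=\nu(f(T))/\tau\tag{4}$$
is an $(n,R,S)$-functional.

**Lemma 7 (interpolation).** *Let $\varphi$ be an $(n,R,S)$-functional. Suppose $g\in\mathcal A$ satisfies $\sup_S|g|\le s$ and $|g^j|_1\le C$ for all $j\ge0$. Put $\beta=\min(1,|\varphi(g)|)$. Then for every integer $\ell\ge1$,*
$$\beta^{2\ell}\le5\sqrt{n/R}\,s^{2\ell}+64C^2\ell^2/R.\tag{5}$$
*In particular, if $C$ and $s\in(0,1)$ are fixed and $R=\lceil n^\alpha\rceil$, then $|\varphi(g)|\le s^\theta+o(1)$.*

*Proof.* We may assume $\beta>0$. Changing the sign of $g$ if necessary, we may also assume $\varphi(g)>0$. Put $y=g/\beta$, so that $\varphi(y)\ge1$. We use the polynomial identity
$$y^{2\ell}-2\ell y+2\ell-1=\ell(y-1)^2+\sum_{j=0}^{\ell-2}(\ell-1-j)\,(y^{j+2}-y^j)^2 .$$
Each series being squared has norm at most $2C\beta^{-\ell}$, and the coefficients on the right sum to at most $\ell^2$. By (F2),
$$\varphi(y^{2\ell})-1\ \ge\ \varphi(y^{2\ell}-2\ell y+2\ell-1)\ \ge\ -64C^2\ell^2\beta^{-2\ell}/R .$$
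Multiplying by $\beta^{2\ell}$ and applying (F3) to $g^{2\ell}$ gives (5).

For $s\in(0,1)$, choose $\ell=\lceil\ln(nR)/(4\ln(1/s))\rceil$. Then $s^{2\ell}\le(nR)^{-1/2}$, so
$$\beta\le(69C^2\ell^2/R)^{1/(2\ell)}.\tag{6}$$
For fixed $C$ and $s$, the right side tends to $s^\theta<1$. Hence $\beta=|\varphi(g)|$ for large $n$, and the last claim follows. ∎

**Lemma 8 (positivity).** *Fix $f\in\mathcal A$ with $f\ge0$ on $[-1,1]$. Then $\varphi(f)\ge-o(1)$ as $R\to\infty$, uniformly over $(n,R,S)$-functionals.*

*Proof.* Given $\varepsilon>0$, choose a polynomial $\tilde f$ with $|f-\tilde f|_1\le\varepsilon$. Then $\tilde f+2\varepsilon$ is positive on a neighbourhood of $[-1,1]$. So for large $m$, the polynomial $h=\tilde f+2\varepsilon+\varepsilon z^{2m}$ is positive on $\mathbb R$. It is therefore a sum of two squares of real polynomials.

Since $|f-h|_1\le4\varepsilon$, (F1) and (F2) give $\varphi(f)\ge-16\varepsilon-O_{f,\varepsilon}(1/R)$. ∎

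The next statement is the core of the paper.

**Proposition 9 (one-sided gaps).** *Fix $\gamma\in(0,1]$ and let $R=\lceil n^\alpha\rceil$. Every $(n,R,[-1,1-\gamma])$-functional satisfies*
$$\varphi(1-z)\ge\kappa\gamma-o(1),$$
*where the error depends only on $n$, $\alpha$ and $\gamma$.*

*Proof.* Fix $N>0$. The cosine maps the strip $|\operatorname{Re}w|<\pi$ onto $\mathbb C\setminus(-\infty,-1]$. Two points of the strip have the same image exactly when they agree up to sign. Since $\cosh(Nw)$ is even, the formula
$$\psi(\cos w)=\cosh(Nw)$$
defines a holomorphic function $\psi$ on $\mathbb C\setminus(-\infty,-1]$; the singularity at $1$ is removable. This function is real on $(-1,\infty)$ and has three properties.

1. For $\lambda\in[0,1]$, we have $\psi(\lambda)\ge\frac12e^{N\arccos\lambda}$.
2. For real $\lambda\ge1$, we have $|\psi(\lambda)|\le1$, because $w$ is then purely imaginary.
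3. For $\operatorname{Re}\lambda\ge0$, we have $|\psi(\lambda)|\le\cosh(N\pi/2)<e^{N\pi/2}$. Indeed, $\operatorname{Re}\cos w=\cos(\operatorname{Re}w)\cosh(\operatorname{Im}w)$, which forces $|\operatorname{Re}w|\le\pi/2$.

Define
$$g(z)=e^{-N\pi/2}\,\psi\Big(\frac{1-z}{\gamma}\Big).$$
This function is holomorphic for $|z|<1+\gamma$ and has real Taylor coefficients. By property 3, $|g|<1$ on the closed unit disc. Hence $|g|\le1$ on the circle $|z|=1+\delta$ for some $\delta\in(0,\gamma)$ depending only on $N$ and $\gamma$. Cauchy's estimates then give
$$|g^j|_1\le\sum_{i\ge0}(1+\delta)^{-i}\qquad\text{for all }j\ge 0.$$
By property 2, $g^2\le e^{-N\pi}$ on $[-1,1-\gamma]$. Lemma 7, applied to $g^2$, yields
$$\varphi(g^2)\le e^{-N\pi\theta}+o(1).\tag{7}$$

Fix $t\in(0,\theta)$ and put $\lambda_0=\sin(\pi t/2)$, so that $\arccos\lambda_0=(1-t)\pi/2$. If $0\le(1-z)/\gamma\le\lambda_0$, property 1 gives $g(z)\ge\frac12e^{-N\pi t/2}$. Since $\lambda_0\le1$, it follows that
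$$\frac{1-z}{\gamma}-\lambda_0+4e^{N\pi t}g(z)^2\ge0\qquad\text{for all }z\in[-1,1].$$
Lemma 8 and (7) now give
$$\frac{\varphi(1-z)}{\gamma}\ge\sin\frac{\pi t}2-4e^{-N\pi(\theta-t)}-o(1).$$
Let $n\to\infty$, then $N\to\infty$, and finally $t\uparrow\theta$. ∎

## 4. Max-Cut and 2-XOR

In this section $X=\tilde{\mathbb E}\,xx^\top$ for an $R$-local pseudodistribution on $\{\pm1\}^n$. This matrix is $R$-locally PSD with unit diagonal, so $\tau=1$ for every $p$.

### Proof of Theorem 2

Take $P=D$. In the 2-XOR case, let $T=D^{-1}A$. Then $\|T\|_\infty=1$ and $2\operatorname{val}(X)-1=\nu(T)$.

In the Max-Cut case, let $J=\mathbf 1p^\top$ and $T=W-J$. Then $\rho(T)\le\rho$. For $j\ge1$ we have $T^j=W^j-J$, so $\|T^j\|_\infty\le2$. Lemma 6(b) gives $\nu(J)=\nu(J^2)\ge-2/R$, and $2\operatorname{val}(X)-1=-\nu(T)-\nu(J)$.

Since $\operatorname{val}(X)\le1$, in both cases
$$2\operatorname{val}(X)-1\le\min(1,|\nu(T)|)+2/R .$$
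Apply (5) to the functional (4), with $S$ the spectrum of $T$, $g=z$, $C=1$ and $s=\rho$. This proves the first claim.

For the second claim, use (6). The assumptions on $\rho$ give $\ell\to\infty$ and $\ell=n^{o(1)}$, so the right side of (6) is $\rho^{\theta-o(1)}$. The term $2/R$ is absorbed because both $\rho$ and $\ln(1/\rho)$ are at least $n^{-o(1)}$. ∎

### Proof of Theorem 1

Proposition 9 needs a constant gap. The following lemma lets us amplify small gaps by taking powers.

**Lemma 10.** *Let $R\ge3$, and let $B$ be $p$-symmetric with all absolute row sums equal to $1$. Then $\nu(I-B^m)\le m\,\nu(I-B)$ for every integer $m\ge1$.*

*Proof.* The Markov chain $|B|$ is reversible with respect to $p$. Let $u_0,\dots,u_m$ be a walk in it with $u_0\sim p$, and let $s_i=\operatorname{sign}B_{u_{i-1}u_i}$. Then
$$\nu(I-B^m)=\mathbb E[1-s_1\cdots s_mX_{u_0u_m}].$$
For signs $s,s'$, the existence of a joint distribution on $x_u,x_v,x_w$ gives
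$$1-ss'X_{uw}\le(1-sX_{uv})+(1-s'X_{vw}).$$
Apply this repeatedly along the walk and take expectations. ∎

Let $L=D-A$. If $Y$ is the Gram matrix of vectors $y_u$, then
$$\langle L,Y\rangle=\tfrac12\sum_{u,v}|A_{uv}|\,\|y_u-\operatorname{sign}(A_{uv})y_v\|^2.\tag{8}$$
Put
$$\eta=2(1-\mathrm{SDP})=\min\{\langle L,Y\rangle:\ Y\succeq0,\ Y_{uu}=1\}.$$
Since $\langle L,X\rangle=2(1-\operatorname{val}(X))$, we must show $\langle L,X\rangle\ge(\kappa-o(1))\eta$. We may assume $\eta>0$.

**Step 1: a positive dual solution.** Delete every satisfiable connected component, without renormalizing the weights. This leaves $\eta$ unchanged and does not increase $\langle L,X\rangle$. Now $L$ is positive definite, since by (8) a nonzero kernel vector would give a satisfying assignment of some component.

Projection onto the unit ball is odd and 1-Lipschitz. By (8), the minimum $\eta$ is therefore unchanged if the constraints $Y_{uu}=1$ are relaxed to $Y_{uu}\ge1$. The relaxed program is strictly feasible. SDP duality thus gives a diagonal matrix $U_0\succeq0$ with $L\succeq U_0$ and $\operatorname{tr}U_0=\eta$. Set
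$$U=(1-\tfrac1n)U_0+\tfrac1n\lambda_{\min}(L)\,I .$$
Then $U$ has positive diagonal, $L\succeq U$, and $\operatorname{tr}U\ge(1-\frac1n)\eta$.

**Step 2: a signed walk.** Take $P=U/\operatorname{tr}U$ and $H=U^{-1}L$. The matrix $H$ is $p$-symmetric, its spectrum lies in $[1,\infty)$, and $\nu(H)=\langle L,X\rangle/\operatorname{tr}U$.

Fix $t>0$ and let $B=I-tH/m$. For a sufficiently large integer $m$, the matrix $B$ has nonnegative diagonal, absolute row sums exactly $1$, and spectrum in $[0,1-t/m]$. So $T=B^m$ has $\|T\|_\infty\le1$ and spectrum in $[0,e^{-t}]$.

Apply Proposition 9 to the functional (4) with $\gamma=1-e^{-t}$, and then Lemma 10:
$$\kappa(1-e^{-t})-o(1)\ \le\ \nu(I-T)\ \le\ t\,\nu(H)\ \le\ \frac{t\,\langle L,X\rangle}{(1-1/n)\,\eta}.$$
The error term depends only on $n$, $\alpha$ and $t$. Divide by $t$, let $n\to\infty$, and then let $t\to0$. ∎

## 5. Proof of Theorem 3

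**(a)** The PSD cone is self-dual. By separation, the distance from $X$ to this cone in the entrywise maximum norm is
$$\max\Big\{-\langle M,X\rangle:\ M\succeq0,\ \sum_{u,v}|M_{uv}|\le1\Big\}.$$
Take $M\succeq0$ with $\sum|M_{uv}|=1$, and discard the indices of its zero rows. Put $p_u=\sum_v|M_{uv}|$ and $T=-P^{-1}M$. Then $T$ is $p$-symmetric, $\|T\|_\infty=1$, and its spectrum lies in $[-1,0]$. Also $\nu(T)=-\langle M,X\rangle$ and $\tau\le1$.

If $\tau=0$, then $\nu(T)=0$. Otherwise, Proposition 9 with $\gamma=1$ gives $\nu(T)/\tau\le1-\kappa+o(1)$. This proves (a).

**(b)** A BasicSDP solution consists of a distribution on the variables of each constraint, together with a PSD matrix indexed by the constant $1$ and the indicators $\mathbf 1[x_i=a]$. The matrix must agree with the moments of these distributions. So it suffices to turn an $R$-local pseudodistribution $\mu$ into a $k$-local one of nearly the same value whose second-moment matrix is PSD.

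Put $\alpha=1-\delta$. Let $1,\chi_1,\dots,\chi_{q-1}$ be a real orthonormal basis of the functions on $[q]$ under the uniform measure. Then $|\chi_a|\le\sqrt q$. The matrix
$$X_{ia,jb}=\tilde{\mathbb E}[\chi_a(x_i)\chi_b(x_j)]-\tilde{\mathbb E}[\chi_a(x_i)]\,\tilde{\mathbb E}[\chi_b(x_j)]$$
is $R$-locally PSD. It has order at most $qn$ and diagonal entries at most $q$.

For each $\alpha'<\alpha$, we have $R\ge\lceil(qn)^{\alpha'}\rceil$ when $n$ is large. By (a) and the continuity of $\kappa$ in $\alpha$, there is $Y\succeq0$ such that all entries of $Y-X$ have absolute value at most $q\eta$, where $\eta=1-\kappa+o(1)$. For large $n$ we have $\eta\le2\delta^2$.

Let $Z$ be $Y-X$ with the diagonal blocks $i=j$ set to zero. Each removed block has operator norm at most $q^2\eta$, so
$$X+Z\succeq-q^2\eta I.$$
Put $\xi=k^2q^4\eta$. If $\xi>1$ there is nothing to prove. Otherwise, for $|S|\le k$ define
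$$\mu'_S(x)=(1-\xi)\mu_S(x)+q^{-|S|}\Big(\xi+(1-\xi)\sum_{\substack{i,j\in S\\ i<j}}\sum_{a,b}Z_{ia,jb}\,\chi_a(x_i)\chi_b(x_j)\Big).$$
The double sum has at most $k^2q^2$ terms, each of absolute value at most $q^2\eta$. Hence $\mu'_S\ge(1-\xi)\mu_S\ge0$ pointwise. Since each $\chi_a$ has mean zero, the $\mu'_S$ are consistent probability distributions.

In the basis $(1,\chi_a(x_i))$, their second-moment matrix is
$$(1-\xi)\big(vv^\top+0\oplus(X+Z)\big)+\xi I,\qquad v=\big(1,(\tilde{\mathbb E}\chi_a(x_i))_{i,a}\big).$$
This is PSD because $\xi\ge q^2\eta$. The constraints take values in $[0,1]$, so
$$\mathrm{BasicSDP}\ge(1-\xi)\,\mathrm{SA}_R\ge\mathrm{SA}_R-2k^2q^4\delta^2.\qquad∎$$

## 6. Proof of Theorem 4

**(a)** For a stochastic $p$-symmetric matrix $M$, write
$$\mathcal E(M)=\sum_{u,v}p_uM_{uv}\,d(u,v).$$
Let $J=\mathbf1p^\top$ and $V=\mathcal E(J)$. We may assume $V>0$ and $\gamma>0$.

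Choose a vertex $o$ with $\sum_up_ud(u,o)\le V$, and put
$$X'_{uv}=\tfrac12\,\tilde{\mathbb E}[(x_u-x_o)(x_v-x_o)].$$
This matrix is $(R-1)$-locally PSD. Let $\nu'$ and $\tau'$ be the associated quantities from Section 2. We have $X'_{uu}=2d(u,o)$ and $X'_{uu}+X'_{vv}-2X'_{uv}=2d(u,v)$. Therefore
$$\tau'\le2V,\qquad\nu'(I-M)=\mathcal E(M)$$
for every stochastic $p$-symmetric $M$.

Fix $t>0$. Let $B=I-\frac{t}{\gamma m}(I-W)$, with the integer $m$ so large that $B$ is stochastic and has nonnegative spectrum. The matrix $T=B^m$ satisfies $TJ=JT=J$. Its spectrum on the range of $I-J$ lies in $[0,e^{-t}]$.

For $f\in\mathcal A$, define
$$M_f=f(T)(I-J),\qquad\varphi(f)=\nu'(M_f)/V .$$
Then $\varphi(1)=1$. Moreover $M_f$ is $p$-symmetric, and
$$M_f^2=M_{f^2},\qquad\|M_f\|_\infty\le2|f|_1,\qquad\rho(M_f)\le\sup_{[0,e^{-t}]}|f|.$$
Lemma 6 with $r=R-1$ now gives (F1)–(F3). Here we use that, for $4\le R\le n$, we have $8/(R-2)\le16/R$ and $2(1+\sqrt{n/(R-2)})\le5\sqrt{n/R}$.

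Since $M_{1-z}=I-T$, Proposition 9 gives
$$\mathcal E(T)/V\ge\kappa(1-e^{-t})-o(1).$$
The triangle inequality for $d$ gives, as in Lemma 10,
$$\mathcal E(T)\le m\,\mathcal E(B)=\frac t\gamma\,\mathcal E(W).$$
Combine these two inequalities, let $n\to\infty$, and then let $t\to0$.

**(b)** Let
$$\Phi=\min_S\frac{|E(S,\bar S)|}{|S||\bar S|},\qquad h=\min_{|S|\le n/2}\frac{|E(S,\bar S)|}{|S|},$$
with $S$ ranging over nonempty proper subsets. Then $h\ge n\Phi/2$, and we may assume $h>0$.

We use the expander flow theorem of Arora, Rao and Vazirani [ARV]. It states that, for absolute constants $b,c>0$, there are symmetric demands $f_{uv}\ge0$ and a number $\Delta\ge ch/\sqrt{\log n}$ such that:

- the demands can be routed simultaneously in the graph with unit edge capacities;
- $\sum_vf_{uv}=\Delta$ for every $u$;
- $\sum_{u\in S,v\notin S}f_{uv}\ge b\Delta|S|$ whenever $|S|\le n/2$.

By Cheeger's inequality, the walk matrix $f/\Delta$ has spectral gap at least $b^2/2$. Its stationary distribution is uniform. Apply the triangle inequality along the flow paths, and then part (a):
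$$\sum_{uv\in E}d(u,v)\ \ge\ \sum_{u<v}f_{uv}\,d(u,v)\ \ge\ (\kappa-o(1))\,\frac{b^2\Delta}{2n}\sum_{u<v}d(u,v).$$
So the value of the relaxation is $\Omega(\alpha\Phi/\sqrt{\log n})$. ∎

## 7. Proof of Proposition 5

We use three known results.

- [CMM, Theorem 5.3]: For every $\delta>0$ there are $a>0$ and arbitrarily large $n$-vertex graphs with $\mathrm{OPT}\le\frac12+\delta$ and $\mathrm{SA}_{\lceil n^a\rceil}\ge1-\delta$.
- [CW]: If $\mathrm{SDP}\ge\frac12+s$, then $\mathrm{OPT}\ge\frac12+\Omega(s/\log(1/s))$.
- [CR]: Let a random $N$-vertex graph have independent edges and minimum expected degree $d_0\gg\log N$. With high probability, its walk eigenvalues are within $O(\sqrt{\log N/d_0})$ of those of the weighted graph of edge probabilities.

By the first two results, there are $a>0$ and arbitrarily large graphs without isolated vertices that satisfy
$$\mathrm{SDP}\le\tfrac12+\tfrac\varepsilon8,\qquad\mathrm{SA}_{\lceil n^a\rceil}\ge1-\tfrac\varepsilon4.$$
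Let $G$ be the $0/1$ adjacency matrix of such a graph. SDP duality gives a diagonal matrix $U$ with
$$M=G+U\succeq0,\qquad\operatorname{tr}U\le\frac\varepsilon4\sum_{u,v}G_{uv}.$$
All entries of $M$ lie in $[0,n^2]$.

Replace each vertex by $m=n^3$ copies, giving $N=n^4$ vertices. Join distinct vertices $(u,i)$ and $(v,j)$ independently with probability $M_{uv}/n^2$.

**Eigenvalues.** The expected adjacency matrix is
$$n^{-2}\big(M\otimes\mathbf 1\mathbf 1^\top-U\otimes I\big)\ \succeq\ -n^{-2}\,U\otimes I .$$
The expected degree of $(u,i)$ is at least $\max\{n,\,(m-1)U_{uu}/n^2\}$. So the walk matrix of the expected graph has least eigenvalue at least $-1/(m-1)$. By [CR], with high probability the sampled graph satisfies
$$\lambda_{\min}(W)\ge-O\big(\sqrt{\log n/n}\big)\ge-N^{-1/10}.$$
The standard bound $\mathrm{OPT}\le\frac12(1-\lambda_{\min}(W))$ gives the claim about $\mathrm{OPT}$.

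**Sherali–Adams value.** Give every copy $(u,i)$ the value $x_u$ from the original pseudodistribution. The result is still $\lceil n^a\rceil$-local.

In expectation, the edges between copies of the same vertex number at most $\varepsilon/4$ times the remaining edges. The remaining edges are cut with average pseudoprobability at least $1-\varepsilon/4$. The total number of edges and the pseudo-expected number of cut edges are sums of independent $[0,1]$-valued variables with means tending to infinity, so both concentrate. With high probability, the value is therefore at least
$$\frac{1-\varepsilon/4}{1+\varepsilon/4}-o(1)\ge1-\varepsilon .$$
Taking $\alpha=a/4$ completes the proof. ∎
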